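\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\x}{\mathbf x}
\newcommand{\m}{\mathbf m}
\newcommand{\w}{\mathbf w}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\df}{def}

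\title{A discontinuous rigidity transition in a three-dimensional lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two vertices of a graph are linked if, for a generic placement of the graph in $\RR^3$, no infinitesimal motion changes the distance between them. In the binomial random graph, a giant set of pairwise linked vertices is known to appear in a jump. We prove that this also happens in a three-dimensional lattice. Keep each edge of the pyrochlore lattice with probability $p$ close to $1$, and join each pair of vertices at distance at most two with probability $q$. We show that there is a threshold $q_c=\Theta(1-p)$ with the following properties. For all $q\le q_c$, including $q=q_c$, the diameters of the rigid clusters have a uniform stretched exponential tail. For all $q>q_c$, a unique infinite rigid cluster covers all but a $(1-p)^{3/2}$ fraction of the vertices. The density of degrees of freedom is not differentiable at $q_c$.

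The proof does not need a combinatorial characterization of rigidity. Its main tool is a concentration inequality, valid in every matroid, for an average of bases adapted to a random subset of the ground set.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph, and let $\x:V\to\RR^3$ be \emph{generic}, meaning that its coordinates are algebraically independent over the rationals. An \emph{infinitesimal motion} of the framework $(G,\x)$ is a map $\m:V\to\RR^3$ such that
\[
(\m_u-\m_v)\cdot(\x_u-\x_v)=0
\]
for every edge $uv$. Two vertices $u,v$ are \emph{linked} if they satisfy this equation for every infinitesimal motion, and $G$ is \emph{rigid} if all pairs are linked. These notions depend only on $G$~\cite{AR}, and they have analogues in every dimension $d$. In an infinite graph, two vertices are linked if they are linked in some finite subgraph.

A basic question about a random graph is how its large rigid parts come into existence. For the binomial random graph, Kasiviswanathan, Moore and Theran~\cite{KMT} showed that in the plane a giant rigid component appears at an explicit threshold, and that it has linear size as soon as it appears. Lew, Nevo, Peled and Raz~\cite{LNPR} conjectured the location of the threshold in every dimension, and Krivelevich, Lew and Michaeli~\cite{KLM} determined it up to a constant factor. Peled~\cite{Peled} then proved that, for every $d\ge2$, the largest set of pairwise linked vertices jumps from size $o(\sqrt n)$ to linear size at the $d$-orientability threshold. So, unlike connectivity, rigidity appears discontinuously.

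For random subgraphs of lattices, the model is known as \emph{rigidity percolation}. Holroyd~\cite{Holroyd} and H\"aggstr\"om~\cite{Haggstrom} studied the existence and uniqueness of infinite rigid components. The order of the transition has been studied mainly by simulation. Jacobs and Thorpe~\cite{JT} found a continuous transition on the planar triangular lattice, whereas Chubynsky and Thorpe~\cite{CT} found a first-order transition on three-dimensional lattices. We are not aware of an earlier proof that the jump seen in random graphs survives on any finite-dimensional lattice. Two difficulties stand in the way. The local tree structure used for random graphs is absent, and in dimension three rigidity is not described by edge counts.

In this paper, we prove that the jump does survive in three dimensions. We work with the \emph{pyrochlore lattice} $\LL$, the standard network of corner-sharing tetrahedra. Let $e_0=0$, and let $e_1,e_2,e_3$ be the standard basis of $\ZZ^3$. The \emph{tetrahedra} are the sets
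\[
2x+\{e_0,e_1,e_2,e_3\}\quad\text{and}\quad 2x-\{e_0,e_1,e_2,e_3\},\qquad x\in\ZZ^3,
\]
and $\LL$ is the union of the complete graphs on these sets. Each vertex lies in two tetrahedra. Thus $\LL$ has three edges per vertex, the number required by Maxwell's count. The coordinates above only define the graph; rigidity always refers to a generic placement.

Let $\HH$ be the graph joining all pairs at distance at most two in $\LL$. We call the edges of $\LL$ \emph{bars}, and the other edges of $\HH$ \emph{braces}. Let $\LL(p,q)$ be the union of a $p$-random subgraph of $\LL$ and an independent $q$-random subgraph of $\HH$. Randomly braced lattices of this kind were studied, in the plane, by Zhang, Rocklin, Chen and Mao~\cite{ZRCM}.

A \emph{rigid cluster} of $G\subseteq\HH$ is a maximal set of vertices that are pairwise linked in $G$ and induce a connected subgraph of $\LL\cup G$. As in~\cite{CT,Peled}, the subgraph of $G$ induced by a cluster is not itself required to be rigid. Every rigid subgraph of $G$ is contained in a cluster. We write $o$ for the origin.

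\begin{theorem}[Discontinuous transition]\label{thm:main}
There exist $\eps_0,c,C>0$ such that for every $p\in[1-\eps_0,1)$ there is $q_c=q_c(p)$, with $(1-p)/4\le q_c\le C(1-p)$, for which the following hold for $G\sim\LL(p,q)$.
\begin{enumerate}
\item[(i)] If $q\le q_c$, then for every $s\ge1$,
\[
\pr(o\text{ lies in a rigid cluster of diameter at least }s)\le C\exp(-cs^{1/4}).
\]
\item[(ii)] If $q>q_c$, then almost surely $G$ has exactly one infinite rigid cluster, and $o$ lies in it with probability at least $1-(1-p)^{3/2}$.
\end{enumerate}
\end{theorem}

Note that the constants in (i) do not deteriorate as $q$ approaches $q_c$. At the threshold the rigid clusters have bounded mean size, and after any increase in $q$ one cluster contains nearly all the vertices.

The transition is also of first order in the thermodynamic sense. Restrict $\LL(p,q)$ to a box, and divide the expected dimension of its space of infinitesimal motions by the number of vertices. Let $f(q)$ be the limit of this ratio as the box grows.

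\begin{corollary}[Degrees of freedom]\label{cor:dof}
For $p$ as in Theorem~\ref{thm:main}, the function $f$ is well defined and convex, and its one-sided derivatives satisfy
\[
f'(q_c-)\le-c<-C(1-p)^{3/2}\le f'(q_c+).
\]
\end{corollary}

Our main technical tool concerns an arbitrary matroid on a finite ground set $E$. Let $\omega\subseteq E$ contain each element $e$ independently with probability $p_e\in(0,1)$. Given $\omega$, let $T_e$, $e\in E$, be independent exponential variables, of rate $1-p_e$ if $e\in\omega$ and of rate $p_e$ otherwise. Give $e$ the label $-T_e$ if $e\in\omega$, and the label $T_e$ otherwise. Let $B$ be the base chosen greedily in increasing order of labels, so that $B\cap\omega$ spans $\omega$. We define the \emph{averaged base} of $\omega$ by
\[
b_e=\pr(e\in B\mid\omega),\qquad e\in E .
\]
Each $b_e$ may depend on all of $\omega$. Nevertheless, linear statistics of $b$ behave like sums of independent variables.

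\begin{theorem}[Averaged bases]\label{thm:conc}
For every $\Lambda>0$ there is $K=K(\Lambda)$, independent of the matroid and of the $p_e$, such that for all $\phi:E\to[-1,1]$ and $|\lambda|\le\Lambda$,
\[
\E\exp\Big(\lambda\sum_{e}\phi_e(b_e-\E b_e)\Big)\le\exp\Big(K\lambda^2\sum_{e:\,\phi_e\ne0}p_e(1-p_e)\Big).
\]
\end{theorem}

We apply this to the rigidity matroid of $\HH$ on a large torus. Let $A$ be a component of the complement of a rigid cluster. We show that every base adapted to $G$ has too few edges meeting $A$, by an amount proportional to the surface area of $A$. By Theorem~\ref{thm:conc}, the fluctuations are only of the order of the square root of the enclosed volume. In three dimensions the surface term is the larger one, so large interfaces are unlikely. This holds uniformly in $q$, and the threshold never has to be located.

\begin{remark}
The comparison of surface and volume terms is the Imry--Ma argument~\cite{IM} for the random field Ising model, and our union bound over interfaces follows Chalker~\cite{Chalker} and Fisher, Fr\"ohlich and Spencer~\cite{FFS}. The proofs of long-range order in that model, by Imbrie~\cite{Imbrie}, Bricmont and Kupiainen~\cite{BK}, and Ding and Zhuang~\cite{DZ}, use a symmetry between the two phases. The rigid and flexible phases have no such symmetry, and Theorem~\ref{thm:conc} takes its place.
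\end{remark}

Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:surface} we prove the deterministic surface estimate, and in Section~\ref{sec:peierls} we use it to rule out large interfaces. Theorem~\ref{thm:main} and Corollary~\ref{cor:dof} are proved in Section~\ref{sec:transition}. The proof of Theorem~\ref{thm:conc}, which is independent of the rest, is given in Section~\ref{sec:conc}. Section~\ref{sec:concluding} contains further remarks and questions.

\paragraph{Notation and terminology}
Distances are graph distances in $\LL$. A set is \emph{$R$-connected} if any two of its vertices are joined within it by steps of length at most $R$. For a vertex set $A$, let $\partial A$ be the set of bars with exactly one endpoint in $A$, let $E_A$ be the set of edges of $\HH$ with at least one endpoint in $A$, and let $K(A)$ be the complete graph on $A$. A \emph{defect} of $G$ is a bar that is missing from $G$ or a brace that is present in $G$. For a function $\eta$ on edges, we write $\eta(F)=\sum_{e\in F}\eta_e$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

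\section{Preliminaries}\label{sec:prelim}

\subsection{Infinitesimal rigidity}

The rigidity matrix of $(G,\x)$ has one row for each of the equations defining an infinitesimal motion. Its rows define the \emph{rigidity matroid}, whose rank function we denote by $r$. A pair is linked in $G$ exactly when its row is spanned by the rows of $G$. A \emph{stress} is a linear dependence among the rows, that is, a map $\sigma:E\to\RR$ with $\sum_{v}\sigma_{zv}(\x_v-\x_z)=0$ at every vertex $z$.

We use the following standard facts (see, for example,~\cite{GSS}).
\begin{itemize}
\item If $|Z|\ge3$, then $r(K(Z))=3|Z|-6$. On a set of pairwise linked vertices, every infinitesimal motion agrees with a \emph{trivial} motion $v\mapsto\mathbf t+\w\times\x_v$.
\item If two sets of pairwise linked vertices share three vertices, then their union is pairwise linked. A vertex with three neighbours in a pairwise linked set is linked to all of that set.
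\item Adding a new vertex of degree at most three preserves independence.
\end{itemize}
We also need the following form of an observation of Connelly~\cite{Connelly}.

\begin{lemma}\label{lem:connelly}
Let $\sigma$ be a stress and $\m$ an infinitesimal motion of a generic framework. Then $\sum_v\sigma_{zv}(\m_v-\m_z)=0$ at every vertex $z$.
\end{lemma}

\begin{proof}
The map sending a placement to its squared edge lengths has constant rank near $\x$. Hence it maps a small neighbourhood of $\x$ onto a submanifold, and the stresses of a placement in this neighbourhood are the normal vectors at its image. Moreover, $\m$ is the initial velocity of a smooth curve $\x(t)$ in the fibre through $\x$. The image of $\x(t)$ is constant, so $\sigma$ is a stress of $\x(t)$ for all small $t$. Differentiate the equation at $z$.
\end{proof}

\subsection{The lattice and its tori}

The lattice $\LL$ is $6$-regular, and $\HH$ is $24$-regular. The automorphisms of $\LL$ act transitively on vertices and on bars. Let $\DD$ be the graph on the tetrahedra in which two of them are adjacent if they share a vertex. This is the diamond lattice, which is connected and has one end. Two adjacent tetrahedra span a copy of $K_7$ in $\HH$.

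Order the vertices by a generic linear functional. The neighbours of a vertex come in three opposite pairs, so every vertex has three lower and three higher neighbours in $\LL$. In particular, every finite subgraph of $\LL$ is independent.

For a large power of two $L$, the \emph{torus} is obtained by identifying vertices modulo $2L\ZZ^3$. We keep the notation $V$, $\LL$, $\HH$ and $\LL(p,q)$ for it, and put $n=|V|=4L^3$. Like any finite graph, the torus is placed generically in $\RR^3$. By gluing copies of $K_7$, and by deleting the bars that wrap around, respectively, we get
\begin{equation}\label{eq:ranks}
r(\HH)=3n-6,\qquad r(\LL)\ge3n-CL^2 .
\end{equation}

The \emph{sites} of the torus are the points of $(\ZZ/L\ZZ)^3$, with the usual adjacency. The vertex $2x+e_i$ belongs to the site $x$. We assign each edge of $\HH$ to the site of one of its endpoints, in a translation-invariant way. Then each site owns $48$ edges.

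\subsection{Connected boundaries}

We recall an argument of Babson and Benjamini~\cite{BB} and Tim\'ar~\cite{Timar}. Let $X$ be a connected graph on which $\ZZ^3$ acts freely, with finitely many orbits of vertices and edges. Its cycle space is generated by cycles of bounded length, which we call \emph{short}. Partition a cut of $X$ into \emph{classes}, using the equivalence relation generated by lying on a common short cycle. Each class meets every short cycle in an even number of edges, so it is itself a cut. If both sides of the original cut are connected, there is therefore only one class.

Applying this to $\DD$, we fix a constant $R\ge2$ with the following property.
\begin{enumerate}
\item[($*$)] Suppose that a set $\cK'$ of tetrahedra and its complement are both connected in $\DD$. Choose one vertex from each member of $\cK'$ that is adjacent to the complement. Then the chosen vertices form an $R$-connected set.
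\end{enumerate}

\begin{lemma}\label{lem:boundary}
Let $A$ and $V\sm A$ be non-empty $R$-connected subsets of the torus. Then the smaller of the two has diameter at most $C|\partial A|$, and $\partial A$ is owned by a connected set of at most $C|\partial A|$ sites.
\end{lemma}

\begin{proof}
Let $X$ join the vertices at distance at most $R$. The cut of $X$ defined by $A$ has at most $C|\partial A|$ edges. Partition it into classes as above, and let $c_0$ be a small constant.

Suppose that some class $\Pi$ has diameter at most $c_0L$. Its lift to the infinite lattice meets every short cycle evenly, so it is a finite cut. One side of this cut has diameter at most $C\diam\Pi$. Its projection is a set of fewer than $n/2$ vertices of the torus, whose cut is $\Pi$. Since $A$ and $V\sm A$ are connected in $X$, this set is one of them, and $\Pi$ is the only class. Both assertions follow.

Otherwise, every class has at least $cL$ edges. Then $|\partial A|\ge cL$, which gives the first assertion. There are at most $C|\partial A|/L$ classes, and joining them by paths of length at most $CL$ gives the second.
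\end{proof}

\subsection{Entropy inequalities}

For a positive random variable $Y$, let $\Ent Y=\E[Y\log Y]-\E Y\log\E Y$. We use two standard inequalities (see~\cite[Chapter~4]{BLM}). First, if $Y$ is a function of independent variables indexed by $e$, and $\Ent_e$ denotes the entropy with respect to the variable $e$ alone, then
\begin{equation}\label{eq:tensor}
\Ent Y\le\sum_e\E\Ent_eY .
\end{equation}
Second, for every bounded random variable $W$,
\begin{equation}\label{eq:dual}
\E[WY]\le\Ent Y+\E Y\cdot\log\E e^{W}.
\end{equation}

\section{A surface estimate for rigid clusters}\label{sec:surface}

In this section, $G$ is an arbitrary spanning subgraph of $\HH$ on the torus. A \emph{hole} of a rigid cluster $Z$ is a maximal $R$-connected subset $A$ of $V\sm Z$. Every edge of $\HH$ that leaves $A$ ends in $Z$, and $V\sm A$ is $R$-connected. Let $\df(A)$ be the number of defects with an endpoint within distance three of $\partial A$.

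A set $A$ meets exactly $3|A|+\frac12|\partial A|$ bars. The next proposition shows that, for a hole, a base adapted to $G$ falls short of this number.

\begin{proposition}\label{prop:surface}
Let $Z$ be a rigid cluster of $G$ with $|Z|\ge4$, and let $A$ be a hole of $Z$. Let $B$ be a base of $\HH$ such that $B\cap G$ spans $G$. Then
\[
|B\cap E_A|\le3|A|+\tfrac49|\partial A|+C\df(A).
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be the space of maps $\sigma:B\cap E_A\to\RR$ that satisfy the stress equation at every vertex of $A$. Then
\begin{equation}\label{eq:sigma}
\dim\Sigma\ge|B\cap E_A|-3|A|.
\end{equation}

Let $\sigma\in\Sigma$. The corresponding combination of rows is supported on $Z$ and is orthogonal to the trivial motions. Hence it lies in the span of the rows of $K(Z)$, which is contained in the span of $B\cap G$. As $B$ is independent, $\sigma$ vanishes outside $G$. Thus $\sigma$ extends, by values on $K(Z)$, to a stress of $G\cup K(Z)$.

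If $\sigma$ vanishes on all edges between $A$ and $Z$, then it is a stress of $B$, and so $\sigma=0$. For $z\in Z$, let $k_z$ be the dimension of the restriction of $\Sigma$ to the edges at $z$. We conclude that
\begin{equation}\label{eq:kz}
\dim\Sigma\le\sum_{z\in Z}k_z .
\end{equation}

By the maximality of $Z$, every $\LL$-neighbour $v\notin Z$ of $Z$ fails to be linked to some vertex of $Z$. So some infinitesimal motion of $G$ vanishes on $Z$ but not at $v$. A generic combination of these is a motion $\m$ that vanishes on $Z$ and at none of these neighbours. It is also a motion of $G\cup K(Z)$. By Lemma~\ref{lem:connelly},
\begin{equation}\label{eq:relation}
\sum_{v\in A}\sigma_{zv}\m_v=0\qquad\text{for all }z\in Z\text{ and }\sigma\in\Sigma .
\end{equation}

Let $j_z$ be the number of bars from $z\in Z$ to $A$, so that $\sum_zj_z=|\partial A|$. Call $z$ \emph{clean} if all the bars of its two tetrahedra are in $G$, and no brace at $z$ is in $G$. A clean vertex with $j_z=0$ has $k_z=0$.

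\begin{claim}\label{claim:local}
Let $z$ be clean, with $j_z>0$. Then each tetrahedron at $z$ has $0$, $2$ or $3$ vertices in $A$, and $j_z\in\{2,3,4,5\}$. In these four cases, $k_z$ is at most $0$, $1$, $1$ and $3$, respectively.
\end{claim}

\begin{proof}
All $\LL$-neighbours of $z$ outside $Z$ lie in $A$, since $R\ge2$. Let $T$ be a tetrahedron at $z$ that is not contained in $Z$. On $T$ we have $\m_v=\w_T\times(\x_v-\x_z)$ for some $\w_T\ne0$. The points of $T\cap Z$ lie on the axis of this rotation, so $|T\cap Z|\le2$. The case $j_z=6$ is impossible, because $Z$ is connected in $\LL\cup G$.

The vectors $\x_v-\x_z$, $v\in T$, span $\RR^3$. Hence the vectors $\m_v$, $v\in T\cap A$, span the plane $\w_T^\perp$. By~\eqref{eq:relation}, $k_z\le j_z-2$.

If $j_z=4$, then each of the two tetrahedra $T,T'$ at $z$ contains one further vertex of $Z$. So $\w_T$ and $\w_{T'}$ point along two different bars at $z$, and they are not parallel. The vectors $\m_v$ then span $\RR^3$, and $k_z\le1$.
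\end{proof}

The claim gives $k_z\le j_z/3$ for all clean $z$ except those with $j_z=5$. Such a vertex $z$ has a unique neighbour $z'\in Z$ in $\LL\cup G$, which we call its \emph{partner}. Their common tetrahedron has two vertices in $A$.

Suppose that $z'$ is clean. Then $j_{z'}\in\{2,4,5\}$. If $j_{z'}=5$, then $Z=\{z,z'\}$, which is excluded. If $z'$ is the partner of two vertices, then $j_{z'}=4$ and $|Z|=3$, which is also excluded. So the pairs $\{z,z'\}$ with $z'$ clean are disjoint. For each of them, the ratio $(k_z+k_{z'})/(j_z+j_{z'})$ is at most $3/7$ if $j_{z'}=2$, and at most $4/9$ if $j_{z'}=4$.

It remains to consider the vertices with $k_z>0$ that are not clean, or whose partner is not clean. There are at most $C\df(A)$ of them, and each has $k_z\le24$. Therefore $\sum_zk_z\le\frac49|\partial A|+C\df(A)$, and the proposition follows from~\eqref{eq:sigma} and~\eqref{eq:kz}.
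\end{proof}

\section{Large interfaces are unlikely}\label{sec:peierls}

Let $G\sim\LL(p,q)$ on the torus, with $0<1-p\le\eps$ and $0<q\le\eps$. The edges of $\HH$ are present independently. Each of them is a defect with probability at most $\eps$, so $p_e(1-p_e)\le\eps$.

Let $b$ be the averaged base of $G$ in the rigidity matroid of $\HH$. Put $\beta_e=\E b_e$ and $\eta_e=b_e-\beta_e$. All bases have the same size, so $\sum_e\eta_e=0$.

For a set $S$ of sites, let $F_S$ be the set of edges owned by $S$, and write $\eta(S)=\eta(F_S)$. We say that an edge set $F$ is \emph{bounded by} a set of sites $\Gamma$ if there is a set of sites $S$ such that:
\begin{itemize}
\item $F\triangle F_S\subseteq F_\Gamma$, and
\item whenever exactly one of two adjacent sites is in $S$, both are in $\Gamma$.
\end{itemize}

\begin{lemma}\label{lem:chaining}
For every $\gamma>0$ there is $\eps>0$ such that, for every integer $N\ge1$, the following holds with probability at least $1-C\exp(-N^{1/4}/2)$. For every connected set $\Gamma$ of at most $N$ sites that contains $0$, the set $F_\Gamma$ contains at most $\gamma N$ defects, and $|\eta(F)|\le C\gamma N$ for every $F$ bounded by $\Gamma$. The constant $C$ does not depend on $\gamma$.
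\end{lemma}

\begin{proof}
We take $\Lambda$ large in terms of $\gamma$, let $K=K(\Lambda)$ be given by Theorem~\ref{thm:conc}, and take $\eps$ so small that $48K\Lambda\eps\le\gamma/2$.

There are at most $e^{CN}$ choices of $\Gamma$ together with a function $\phi:F_\Gamma\to\{0,\pm1\}$. By Theorem~\ref{thm:conc} with $\lambda=\Lambda$, each choice satisfies $\sum_e\phi_e\eta_e>\gamma N$ with probability at most $e^{-\Lambda\gamma N/2}$. A given $F_\Gamma$ contains more than $\gamma N$ defects with probability at most $2^{48N}\eps^{\gamma N}$. So, if $\Lambda$ is large and $\eps$ is small, then with probability at least $1-2e^{-N}$ the assertion on defects holds, and $|\eta(F)-\eta(S)|\le\gamma N$ for all $F$ and $S$ as above. It remains to bound $\eta(S)$.

For $0\le k\le\log_2L$, partition the sites into dyadic cubes of side $2^k$. For such a cube $Q$ with $k<\log_2L$, let $\hat Q$ be its parent, and let
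\[
\alpha_Q=\frac{|S\cap Q|}{|Q|}-\frac{|S\cap\hat Q|}{|\hat Q|}.
\]
Since $\sum_e\eta_e=0$, telescoping gives
\begin{equation}\label{eq:haar}
\eta(S)=\sum_{k}\ \sum_{Q\text{ of side }2^k}\alpha_Q\,\eta(Q).
\end{equation}
Clearly $|\alpha_Q|\le1$. By the $\ell^1$ Poincar\'e inequality in the cube $\hat Q$,
\[
|\alpha_Q|\le8^{-k}\sum_{x\in\hat Q}\Big|1_S(x)-\frac{|S\cap\hat Q|}{|\hat Q|}\Big|\le C4^{-k}|\Gamma\cap\hat Q| .
\]
Thus $\alpha_Q=0$ unless $\hat Q$ meets $\Gamma$. Moreover, the sum of the $|\alpha_Q|$ at scale $k$ is at most $a_k=C_1N4^{-k}$, for an absolute constant $C_1\ge1$.

Let $n_k=\lceil a_k\rceil$. Call a family of at most $n_k$ cubes of side $2^k$ \emph{admissible} if, for some $\Gamma$ as in the statement, all their parents meet $\Gamma$. Let $M_k$ be the maximum of $\sum_Q|\eta(Q)|$ over admissible families. The inner sum in~\eqref{eq:haar} has absolute value at most $\min\{1,a_k\}M_k\le2a_kM_k/n_k$.

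We now count admissible families. Some walk of length at most $2N$ from $0$ visits all of $\Gamma$. List the cubes in the order in which this walk reaches their parents. Measured in units of $2^k$, the successive displacements have total length at most $2N2^{-k}+Cn_k\le C2^kn_k$. So the number of admissible families, with a sign attached to each cube, is at most $(C2^k)^{3n_k}$.

For one signed family, we apply Theorem~\ref{thm:conc} with $\lambda=\Lambda2^{-5k/4}$. The signed sum exceeds $\gamma n_k2^{7k/4}$ with probability at most
\[
\exp\big(-\lambda\gamma n_k2^{7k/4}+48K\lambda^2\eps\,n_k8^k\big)\le\exp\big(-\tfrac12\Lambda\gamma\,n_k2^{k/2}\big).
\]
For $\Lambda$ large, the union bound gives
\[
\pr\big(M_k>\gamma n_k2^{7k/4}\big)\le\exp(-n_k2^{k/2}).
\]
Since $n_k2^{k/2}\ge\max\{2^{k/2},N2^{-3k/2}\}\ge N^{1/4}$, these probabilities sum to at most $C\exp(-N^{1/4}/2)$. Outside these events,
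\[
|\eta(S)|\le\sum_k2a_k\gamma2^{7k/4}=2C_1\gamma N\sum_k2^{-k/4}\le C\gamma N. \qedhere
\]
\end{proof}

We say that a finite non-empty set $W$ of vertices is \emph{near $o$} if $\dist(o,W)\le\diam W+3$. This property passes to finite supersets.

\begin{proposition}\label{prop:peierls}
There is an absolute constant $\eps>0$ such that the following holds for $0<1-p\le\eps$, $0<q\le\eps$, all large $L$, and all $s\ge1$. With probability at least $1-C\exp(-cs^{1/4})$, there is no rigid cluster $Z$ with $|Z|\ge4$ having a hole $A$ for which the smaller of $A$ and $V\sm A$ is near $o$ and has diameter at least $s$.
\end{proposition}

\begin{proof}
We first compute the mean of $b(E_A)$. A base $B$ for which $B\cap G$ spans $G$ has exactly $r(\HH)-r(G)$ edges outside $G$. By~\eqref{eq:ranks}, it therefore contains at most $CL^2$ braces more than the number of defects. There are $12n$ edges, of which $3n$ are bars, and all bars have the same value of $\beta$. So $\beta_e\ge1-4\eps-C/L\ge0.99$ for every bar $e$.

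By vertex-transitivity, the values of $\beta$ on the edges at any vertex sum to $2(3n-6)/n$. Hence, for every $A\subseteq V$,
\[
\beta(E_A)\ge\frac{3n-6}{n}|A|+\tfrac12\beta(\partial A)\ge3|A|-6+0.495|\partial A| .
\]

Now let $Z$ and $A$ be as in the statement, and put $m=|\partial A|$. The vector $b$ is an average of bases to which Proposition~\ref{prop:surface} applies. As $0.495-4/9>1/20$, we obtain
\begin{equation}\label{eq:violation}
|\eta(E_A)|+C\df(A)\ge m/20-6 .
\end{equation}

By Lemma~\ref{lem:boundary}, we have $m\ge cs$ and $\dist(o,\partial A)\le Cm$. By the same lemma, there is a connected set $\Gamma\ni0$ of at most $N=C_2m$ sites that contains every site with a vertex within distance $10$ of $\partial A$. Here $C_2$ is an absolute integer constant. The set $E_A$ is bounded by $\Gamma$, as witnessed by $S=\{x:2x\in A\}$, and $F_\Gamma$ contains all the defects counted by $\df(A)$.

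Choose $\gamma$ so that the conclusion of Lemma~\ref{lem:chaining} bounds the left side of~\eqref{eq:violation} by $m/40$. For $m>240$, inequality~\eqref{eq:violation} then implies that this conclusion fails for $N=C_2m$. Summing the failure probabilities over $m\ge cs$ proves the proposition for large $s$. Bounded values of $s$ are covered by increasing $C$.
\end{proof}

\section{The phase transition}\label{sec:transition}

Let $\eps$ be as in Proposition~\ref{prop:peierls}, and fix $p$ with $0<1-p\le\eps_0$, where $\eps_0$ is a much smaller constant. Put $\delta=(1-p)^{3/2}$. Let $\theta(q)$ be the probability, in the infinite lattice, that $o$ lies in an infinite rigid cluster. This function is non-decreasing.

On the torus, call a rigid cluster \emph{giant} if it has at least four vertices and each of its holes has fewer than $n/2$ vertices. Let $\cG$ be the event that a giant cluster exists, and let $g_L(q)=\pr(\cG)$.

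\begin{lemma}\label{lem:torus}
Let $0<q\le\eps$, and let $L$ be large. Then, on the torus,
\begin{align}
\pr(o\text{ lies in a non-giant cluster of diameter at least }s)&\le Ce^{-cs^{1/4}},\label{eq:small}\\
\pr(\text{a giant cluster has a hole near $o$ of diameter at least }s)&\le Ce^{-cs^{1/4}},\label{eq:bighole}\\
\pr(\text{a giant cluster has a hole near }o)&\le\delta.\label{eq:anyhole}
\end{align}
\end{lemma}

\begin{proof}
A non-giant cluster $Z$ with $|Z|\ge4$ has a hole $A$ with $|A|\ge n/2$. The smaller side $V\sm A$ then contains $Z$. So both~\eqref{eq:small} and~\eqref{eq:bighole} follow from Proposition~\ref{prop:peierls}.

For~\eqref{eq:anyhole}, let $s=(1-p)^{-1/20}$. A hole $A$ near $o$ of diameter less than $s$ lies within distance $2s+3$ of $o$, so we may view it in the infinite lattice. The three lower neighbours of its lowest vertex are in the cluster. One of the three bars to them must be missing from $G$, as otherwise this vertex would be in the cluster as well. In the same way, a bar going up from the highest vertex of $A$ is missing. These two bars are distinct. So the probability in~\eqref{eq:anyhole} is at most $Cs^6(1-p)^2+Ce^{-cs^{1/4}}\le\delta$.
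\end{proof}

To return to the infinite lattice, we need links on the torus to have local witnesses. This holds after sprinkling. The proof combines a boundary estimate, in the spirit of~\cite{AW}, with the sampling argument of~\cite{KKT}.

Let $q<q'$ and $\tau=(q'-q)/(1-q)$. Given $G\sim\LL(p,q)$, add each edge of $\HH$ independently with probability $\tau$. The resulting graph $G'$ has the law $\LL(p,q')$.

\begin{lemma}\label{lem:sprinkle}
Let $e$ be an edge of $\HH$, let $\ell\ge1$, and let $L$ be large. On the torus, the probability that the endpoints of $e$ are linked in $G$, but not in the part of $G'$ within distance $C\ell$ of $e$, is at most $C/(\tau\ell)$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Let $W$ be the vertex set of a cube of $\ell^3$ sites. Let $W_0$ consist of the vertices of $W$ with an $\HH$-neighbour outside $W$. Let $Y$ be the set of edges of $\HH[W]$ whose endpoints are linked in $G$.

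A motion of $G[W]\cup K(W_0)$ is trivial on $W_0$, so it extends to a motion of $G$. Hence $G[W]\cup K(W_0)$ spans $Y$, and
\[
r(G[W]\cup Y)-r(G[W])\le3|W_0|\le C\ell^2 .
\]

Condition on $G$, and expose the added edges of $Y$ in a fixed order. Call an edge of $Y$ \emph{new} if it is not spanned by $G[W]$ and the edges added before it. Each new edge is added with probability $\tau$, and then it raises the rank. So the expected number of new edges is at most $C\ell^2/\tau$. All other edges of $Y$ are spanned by $G'[W]$. The lemma follows by averaging over the at least $\ell^3/2$ translates of $e$ inside $W$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $0<q\le\eps$ and $q'>q$, and suppose that $g=\limsup_Lg_L(q)>0$. Then, in the infinite lattice, $\LL(p,q')$ almost surely has exactly one infinite rigid cluster, and $\theta(q')\ge g-\delta$.
\end{lemma}

\begin{proof}
On the torus, let $Z$ be a giant cluster of $G$ if there is one, and let $Z=\varnothing$ otherwise. Let $I$ be the indicator of $\cG$. Take a local weak limit of $(G',Z,I)$ along a subsequence on which $g_L(q)\to g$. In the limit, $G'\sim\LL(p,q')$ on the infinite lattice, and $\pr(I=1)=g$. By Lemma~\ref{lem:sprinkle}, almost surely the endpoints of every edge of $\HH[Z]$ are linked in $G'$.

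Call a tetrahedron \emph{solid} if it is contained in $Z$. By gluing copies of $K_7$, the union of any connected set of solid tetrahedra is pairwise linked in $G'$.

Call a non-empty $R$-connected subset of $V\sm Z$ a \emph{gap}. On the torus, each gap lies in a hole. So~\eqref{eq:bighole} implies that, almost surely on $\{I=1\}$, the finite gaps near $o$ have bounded diameter. In particular, there is no infinite gap. Similarly, by~\eqref{eq:anyhole}, with probability at least $g-\delta$ we have $I=1$ and no gap is near $o$. From now on, we work on $\{I=1\}$.

For an integer $t\ge0$, let $\cK_t$ consist of the tetrahedra meeting the ball of radius $t$ around $o$, together with all those that can be reached from them in $\DD$ through solid tetrahedra. Suppose that $\cK_t$ is finite, and let $\cK'$ be the infinite component of its complement. No member of $\cK'$ adjacent to $\cK_t$ is solid. Choosing a vertex outside $Z$ from each such member gives a gap $Y$, by~($*$).

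The line $\ZZ e_1$ is a geodesic in $\LL$, and both of its rays enter $\cK'$. So $Y$ has vertices within distance one of $ae_1$ and of $-a'e_1$, for some $a,a'>t$. Hence $Y$ is near $o$, and $\diam Y\ge2t$.

It follows that $\cK_t$ is infinite for large $t$, so the solid tetrahedra have an infinite component. If no gap is near $o$, then both tetrahedra at $o$ are solid and $\cK_0$ is infinite. This gives $\theta(q')\ge g-\delta$.

Finally, let $\cK$ be an infinite component of solid tetrahedra, and let $U$ be its union. Every component of $\DD-\cK$ has a finite boundary, since otherwise~($*$) would give an infinite gap. As $\DD$ has one end, every such component is finite. A subset of $V\sm U$ that is connected in $\HH$ is covered by one of these components. Therefore every infinite rigid cluster meets $U$ in infinitely many vertices, and so it coincides with the cluster containing $U$.

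Thus $G'$ has exactly one infinite rigid cluster with probability at least $g$. By ergodicity, this holds almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_c=\inf\{q>0:\theta(q)>0\}$.

We begin with the upper bound on $q_c$. On the torus, let $u_L(q)$ be the expected number of edges of $\HH$ whose endpoints are not linked in $G$. This function is non-increasing, and
\begin{equation}\label{eq:russo}
\frac{d}{dq}\E r(G)=\frac{u_L(q)}{1-q}.
\end{equation}
By~\eqref{eq:ranks}, $\E r(G)$ is at least $3pn-CL^2$ at $q=0$, and it never exceeds $3n$. Hence
\begin{equation}\label{eq:ubound}
q\,u_L(q)\le3(1-p)n+CL^2 .
\end{equation}

Fix an absolute constant $s$ for which the right side of~\eqref{eq:small} is at most $1/4$. If $q\le\eps$ and $g_L(q)\le1/4$, then with probability at least $1/2$ the origin lies in no cluster of diameter at least $s$. In that case, some edge of $\HH$ within distance $s+3$ of $o$ has unlinked endpoints. By symmetry, there is an absolute constant $c_1>0$ such that
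\begin{equation}\label{eq:unlinked}
g_L(q)\le1/4\quad\Longrightarrow\quad u_L(q)\ge c_1n .
\end{equation}
Let $q_1=4(1-p)/c_1$, which is less than $\eps$. By~\eqref{eq:ubound} and~\eqref{eq:unlinked}, we have $g_L(q_1)>1/4$ for large $L$. Lemma~\ref{lem:transfer} now gives $q_c\le q_1$.

Next, we show that
\begin{equation}\label{eq:gone}
g_L(q)\to1\qquad\text{for }q_c<q\le\eps .
\end{equation}
Fix $s$. For a vertex $v$, consider the event that $v$ lies in a cluster of diameter at least $s$. In the infinite lattice, this is an increasing union of events that depend on bounded neighbourhoods of $v$. One of these local events has probability at least $\theta(q)/2>0$. By the law of large numbers, with probability tending to one, it occurs at $\theta(q)n/4$ or more vertices of the torus. Outside $\cG$, all these vertices lie in non-giant clusters of diameter at least $s$. By~\eqref{eq:small} and Markov's inequality,
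\[
\limsup_L\,(1-g_L(q))\le Ce^{-cs^{1/4}}/\theta(q).
\]
Letting $s\to\infty$ proves~\eqref{eq:gone}. Part (ii) follows from~\eqref{eq:gone} and Lemma~\ref{lem:transfer}.

For the lower bound on $q_c$, let $q_c<q\le\eps$, and let $Z$ be a giant cluster, or the empty set if there is none. By~\eqref{eq:anyhole}, \eqref{eq:gone} and symmetry,
\begin{equation}\label{eq:outside}
\E|V\sm Z|\le(\delta+o(1))n .
\end{equation}
Since $3|Z|-6\le r(G)\le|E(G)|$, we get $3(1-\delta)\le3p+3(1-p)q+9q$. This implies $q\ge(1-p)/4$, and so $q_c\ge(1-p)/4$.

It remains to prove (i). For $0<q<q_c$, Lemma~\ref{lem:transfer} shows that $g_L(q)\to0$. So, by~\eqref{eq:small}, each of the local events considered above has probability at most $Ce^{-cs^{1/4}}$. These probabilities are polynomials in $q$, so the bound also holds at $q=0$ and at $q=q_c$. Passing to the increasing union completes the proof.
\end{proof}

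\begin{proof}[Proof of Corollary~\ref{cor:dof}]
Let $f_L(q)=3-\E r(G)/n$ on the torus. Cutting a large box or torus into boxes of side $\ell$ changes the rank per vertex by at most $C/\ell$. It follows that $f$ exists and that $f_L\to f$. The functions $f_L$ are convex, since the rank is submodular, and hence so is $f$.

For $q<q_c$ we have $g_L(q)\to0$. So~\eqref{eq:russo} and~\eqref{eq:unlinked} give $f_L'(q)\le-c_1$ for large $L$. For $q_c<q\le\eps$, every edge with unlinked endpoints meets $V\sm Z$. So~\eqref{eq:russo} and~\eqref{eq:outside} give $f_L'(q)\ge-C\delta-o(1)$. By convexity, these bounds pass to the one-sided derivatives of $f$ at $q_c$.
\end{proof}

\section{Concentration of averaged bases}\label{sec:conc}

Here we prove Theorem~\ref{thm:conc}. Let $r$ be the rank function of the matroid, and write
\[
b_h=1_{h\in\omega}+a_h-a_h^*,\qquad a_h=\pr(h\in B\sm\omega\mid\omega),\qquad a_h^*=\pr(h\in\omega\sm B\mid\omega).
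\]
The set $E\sm B$ is the greedy base of the dual matroid for the negated labels. So $a^*$ is the vector $a$ associated with the dual matroid, the set $E\sm\omega$ and the probabilities $1-p_e$. It is therefore enough to study $a=a(\omega)$.

For $e\notin\omega$ and $h\in E$, let
\[
\kappa(e,h)=a_h(\omega)-a_h(\omega+e).
\]
Note that $\kappa(e,h)=0$ for $h\in\omega$. The next lemma bounds both the row sums and the weighted column sums of $\kappa$. The column bound is the reason for averaging over the labels, and for our choice of rates.

\begin{lemma}\label{lem:kernel}
For every $\omega$ we have $\kappa\ge0$, and
\[
\sum_{h\notin\omega}\kappa(e,h)\le1\quad\text{for all }e\notin\omega,\qquad
\sum_{e\notin\omega}p_e\,\kappa(e,h)\le p_h\quad\text{for all }h\notin\omega .
\]
\end{lemma}

\begin{proof}
Since $\sum_ha_h(\omega)=r(E)-r(\omega)$, the first sum equals $r(\omega+e)-r(\omega)\le1$.

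Fix $h\notin\omega$. For $t\ge0$, let $\omega_t$ be the union of $\omega$ and the elements $e\notin\omega+h$ with $T_e\le t$. Let $\psi(t)$ be the probability that $\omega_t$ does not span $h$. For $e\notin\omega+h$, let $\psi_e(t)\le\psi(t)$ be the probability that $\omega_t+e$ does not span $h$. Then
\[
a_h(\omega)=\int_0^\infty p_he^{-p_ht}\psi(t)\,dt,\qquad
\kappa(e,h)=\int_0^\infty p_he^{-p_ht}\big(\psi(t)-\psi_e(t)\big)\,dt\ge0 .
\]
Also, $\kappa(h,h)=a_h(\omega)\ge0$.

Each element $e$ enters $\omega_t$ at rate $p_e$, so
\[
-\psi'(t)=\sum_{e\notin\omega+h}p_e\big(\psi(t)-\psi_e(t)\big).
\]
Integrating by parts, we get
\[
\sum_{e\notin\omega+h}p_e\,\kappa(e,h)=-\int_0^\infty p_he^{-p_ht}\psi'(t)\,dt=p_h\psi(0)-p_ha_h(\omega).
\]
Adding the term $e=h$, we find that the second sum equals $p_h\psi(0)\le p_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
We use the entropy method~\cite[Chapter~6]{BLM}. Let $F$ be the support of $\phi$, and put
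\[
X=\sum_h\phi_ha_h,\qquad W=\sum_{h\in F\sm\omega}p_h,\qquad v=\sum_{h\in F}p_h(1-p_h).
\]
For $e\notin\omega$, let $D_e=X(\omega+e)-X(\omega)=-\sum_h\phi_h\kappa(e,h)$. By the first bound in Lemma~\ref{lem:kernel}, we have $|D_e|\le1$, and hence $D_e^2\le\sum_{h\in F\sm\omega}\kappa(e,h)$. By the second bound,
\begin{equation}\label{eq:gradient}
\sum_{e\notin\omega}p_eD_e^2\le W .
\end{equation}

Let $0<\lambda\le3\Lambda$ and $Y=e^{\lambda X}$. Fix the states of all elements other than $e$, and let $y_0$ and $y_1$ be the values of $Y$ when $e\notin\omega$ and when $e\in\omega$. By Jensen's inequality, $\Ent_eY$ is at most the covariance of $Y$ and $\log Y$. Thus
\[
\Ent_eY\le p_e(1-p_e)(y_1-y_0)(\log y_1-\log y_0)\le e^{\lambda}\lambda^2(1-p_e)\,y_0\,p_eD_e^2 .
\]
The factor $1-p_e$ is the probability that $e\notin\omega$. So~\eqref{eq:tensor} and~\eqref{eq:gradient} give
\[
\Ent Y\le e^\lambda\lambda^2\,\E[WY].
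\]

Apply~\eqref{eq:dual} to $tW$, where $t=2e^\lambda\lambda^2$. Since $W$ is a sum of independent variables, we obtain
\[
\frac{\Ent Y}{\E Y}\le\log\E e^{tW}\le\sum_{h\in F}(1-p_h)(e^{tp_h}-1)\le(e^t-1)v\le K_0\lambda^2v,
\]
where $K_0$ depends only on $\Lambda$. The derivative of $\lambda^{-1}\log\E e^{\lambda X}$ equals $\Ent Y/(\lambda^2\E Y)$. Integrating from $0$ gives
\[
\log\E e^{\lambda(X-\E X)}\le K_0\lambda^2v .
\]
Replacing $\phi$ by $-\phi$, we get the same bound for all $|\lambda|\le3\Lambda$.

By duality, this bound also holds for $\sum_h\phi_ha_h^*$. After increasing $K_0$, it holds for the sum of independent variables $\sum_h\phi_h1_{h\in\omega}$ as well. H\"older's inequality, applied to these three terms, proves the theorem with $K=9K_0$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{A single percolation parameter}

Theorem~\ref{thm:main} also yields a periodic graph on which ordinary Bernoulli bond percolation has a discontinuous rigidity transition. For every edge $uv$ of $\HH$, attach to $\LL$ a bipyramid with apexes $u$ and $v$ over a new cycle of length $t$. The bipyramid together with $uv$ is a circuit of the rigidity matroid. So a subgraph of the bipyramid links $u$ to $v$ exactly when it contains all $3t$ edges.

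Hence percolation with parameter $p$ on the new graph links the same pairs of old vertices as $\LL(p,p^{3t})$. A new vertex is linked to no old vertex other than its two apexes. For large $t$, the curve $q=p^{3t}$ lies below $q_c(p)$ at $p=1-\eps_0$, and above it for $p$ close to $1$. The set built in Lemma~\ref{lem:transfer} is connected in $\LL$. So the probability that $o$ lies in an infinite connected set of pairwise linked vertices jumps, as $p$ increases, from $0$ to at least $1-\eps_0^{3/2}$.

\subsection{Some directions for further research}

Our proof needs $p$ to be close to $1$, and it uses the tetrahedra in an essential way in Proposition~\ref{prop:surface}. An analogue of that proposition for $\ZZ^d$, $d\ge3$, would be the main step towards the same result for braced cubic lattices. The cubic lattices simulated in~\cite{CT} are far from our regime, and the order of their transitions remains open. In two dimensions the sum over scales in Lemma~\ref{lem:chaining} diverges, in line with the rounding phenomenon of Aizenman and Wehr~\cite{AW}.

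The proof of Theorem~\ref{thm:main} gives $q_c\ge(1/3-o(1))(1-p)$ as $p\to1$, which is the value predicted by Maxwell's count. Is this asymptotically sharp?

Finally, part (i) of the theorem applies to rigid subgraphs, but part (ii) produces only a set of pairwise linked vertices. Does an infinite rigid subgraph, in the sense of Holroyd~\cite{Holroyd}, also appear in a jump, and does it appear at the same threshold?

\begin{thebibliography}{99}
\small
\bibitem{AW} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990).
\bibitem{AR} L. Asimow and B. Roth, \emph{The rigidity of graphs, II}, J. Math. Anal. Appl. 68 (1979).
\bibitem{BB} E. Babson and I. Benjamini, \emph{Cut sets and normed cohomology with applications to percolation}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
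\bibitem{BK} J. Bricmont and A. Kupiainen, \emph{Phase transition in the 3d random field Ising model}, Comm. Math. Phys. 116 (1988).
\bibitem{Chalker} J. T. Chalker, \emph{On the lower critical dimensionality of the Ising model in a random field}, J. Phys. C 16 (1983).
\bibitem{CT} M. V. Chubynsky and M. F. Thorpe, \emph{Algorithms for three-dimensional rigidity analysis and a first-order percolation transition}, Phys. Rev. E 76 (2007).
\bibitem{Connelly} R. Connelly, \emph{Generic global rigidity}, Discrete Comput. Geom. 33 (2005).
\bibitem{DZ} J. Ding and Z. Zhuang, \emph{Long range order for random field Ising and Potts models}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer, \emph{The Ising model in a random magnetic field}, J. Stat. Phys. 34 (1984).
\bibitem{GSS} J. Graver, B. Servatius and H. Servatius, \emph{Combinatorial Rigidity}, American Mathematical Society, 1993.
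\bibitem{Haggstrom} O. H\"aggstr\"om, \emph{Uniqueness of infinite rigid components in percolation models: the case of nonplanar lattices}, Probab. Theory Related Fields 127 (2003).
\bibitem{Holroyd} A. E. Holroyd, \emph{Existence and uniqueness of infinite components in generic rigidity percolation}, Ann. Appl. Probab. 8 (1998).
\bibitem{Imbrie} J. Z. Imbrie, \emph{The ground state of the three-dimensional random-field Ising model}, Comm. Math. Phys. 98 (1985).
\bibitem{IM} Y. Imry and S.-K. Ma, \emph{Random-field instability of the ordered state of continuous symmetry}, Phys. Rev. Lett. 35 (1975).
\bibitem{JT} D. J. Jacobs and M. F. Thorpe, \emph{Generic rigidity percolation: the pebble game}, Phys. Rev. Lett. 75 (1995).
\bibitem{KKT} D. R. Karger, P. N. Klein and R. E. Tarjan, \emph{A randomized linear-time algorithm to find minimum spanning trees}, J. ACM 42 (1995).
\bibitem{KMT} S. P. Kasiviswanathan, C. Moore and L. Theran, \emph{The rigidity transition in random graphs}, Proceedings of SODA 2011.
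\bibitem{KLM} M. Krivelevich, A. Lew and P. Michaeli, \emph{Combinatorial sufficient conditions for graph rigidity and applications to random graphs}, arXiv:2602.23713.
\bibitem{LNPR} A. Lew, E. Nevo, Y. Peled and O. E. Raz, \emph{Sharp threshold for rigidity of random graphs}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem{Peled} Y. Peled, \emph{On the $d$-rigidity phase transition in random graphs}, arXiv:2605.25711.
\bibitem{Timar} \'A. Tim\'ar, \emph{Cutsets in infinite graphs}, Combin. Probab. Comput. 16 (2007).
\bibitem{ZRCM} L. Zhang, D. Z. Rocklin, B. G. Chen and X. Mao, \emph{Rigidity percolation by next-nearest-neighbor bonds on generic and regular isostatic lattices}, Phys. Rev. E 91 (2015).
\end{thebibliography}

\end{document}
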